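\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cT}{\mathcal T}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{The Alexander--Orbach conjecture for disconnected\\ uniform spanning forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the wired uniform spanning forest of a unimodular random network satisfies the Alexander--Orbach conjecture whenever it is disconnected, provided that the conductance of the root has a finite second moment. Intrinsic $n$-balls have volume of order $n^2$, and the $n$-step random walk on the forest has displacement of order $n^{1/3}$ and return probability of order $n^{-2/3}$. No heat kernel estimate is assumed. For graphs of bounded degree we also determine the limit law of the rescaled volume, which is universal up to a scale factor. The results apply to supercritical percolation clusters and degenerate random conductance models in dimensions $d\ge5$, and to nonamenable unimodular graphs.
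\end{abstract}

\section{Introduction}

Alexander and Orbach \cite{AO} predicted that large critical percolation clusters have spectral dimension $4/3$. Their prediction is now understood as a feature of mean-field behaviour, common to many random fractals. In this regime a ball of intrinsic radius $n$ has volume about $n^2$, and after $n$ steps a random walk has travelled a distance of about $n^{1/3}$ and is at its starting point with probability about $n^{-2/3}$. This has been proven for critical branching processes \cite{Kes,BK} and, in high dimensions, for oriented percolation \cite{BJKS}, percolation \cite{KN} and the uniform spanning forest \cite{Hut}. The high-dimensional proofs all start from a quantitative estimate, on a two-point function or a heat kernel, that holds uniformly over the underlying graph.

The uniform spanning forest also has a purely qualitative sign of high dimensionality: it breaks into more than one tree. On $\Z^d$ this happens exactly when $d\ge5$, which is also exactly when Alexander--Orbach scaling holds without correction. It is natural to ask whether disconnection alone forces mean-field behaviour. The question matters most for disordered graphs, such as supercritical percolation clusters, where uniform estimates are false. We answer it positively for all unimodular random networks satisfying a second moment condition.

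\subsection{The wired uniform spanning forest}

A \textbf{network} is an infinite, connected, locally finite simple graph $G$ with positive edge conductances $c(e)$. We write $c(x)$ for the total conductance at a vertex $x$ and set $c(A)=\sum_{x\in A}c(x)$. A graph is a network with unit conductances. Exhaust $G$ by finite sets, identify the complement of each set to a point, and sample a spanning tree of the resulting finite network with probability proportional to the product of its conductances. The weak limit is the \textbf{wired uniform spanning forest} $\fF$ \cite{Pem,BLPS}.

Barlow and J\'arai \cite{BJ} proved that the trees of $\fF$ have quadratic volume growth on $\Z^d$ for $d\ge5$. The closest earlier work to ours is that of Hutchcroft \cite{Hut}, who proved the Alexander--Orbach conjecture on these lattices, and more generally under a uniform bubble condition of the form
\[
\sum_{n\ge0}(n+1)\sup_{x,y}p_n(x,y)<\infty
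\]
on the transition probabilities of $G$. This condition fails as soon as $G$ contains arbitrarily long unbranched paths, as supercritical percolation clusters do. The related results for large finite graphs \cite{PR,MNS,ANS} also rest on quantitative hypotheses; see \cite{MSS} for diameter bounds with random conductances. On $\Z^4$ the forest is connected, and logarithmic corrections appear \cite{HS,HH,Liu}.

\subsection{Unimodularity and asymptotic notation}

A random rooted network $(G,\rho)$ is \textbf{unimodular} if it satisfies the mass-transport principle
\[
\E\sum_x f(G,\rho,x)=\E\sum_x f(G,x,\rho)
\]
for every measurable, isomorphism-invariant $f\ge0$. It is \textbf{ergodic} if every event that does not depend on the root has probability zero or one. Adding random marks with an isomorphism-invariant conditional law, such as $\fF$, preserves unimodularity. A property that holds almost surely at the root holds almost surely at every vertex. We refer to \cite{AL} for these facts.

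For positive random variables $Z_n$ and numbers $a_n>0$, we write $Z_n=O_\P(a_n)$ if $(Z_n/a_n)_{n\ge1}$ is tight. We write $Z_n=\Theta_\P(a_n)$ if $(a_n/Z_n)_{n\ge1}$ is tight as well.

\subsection{Statement of results}

Let $d$ be the graph distance in $\fF$ and let $\fB(n)=\{x:d(\rho,x)\le n\}$.

\begin{theorem}[Volume growth]\label{thm:vol}
Let $(G,\rho)$ be a unimodular random network with $\E[c(\rho)^2]<\infty$, and suppose that $\fF$ is almost surely disconnected. Then
\[
|\fB(n)|=\Theta_\P(n^2).
\]
Moreover, there is a universal constant $C$ such that, almost surely, $n^2(\log n)^{-C}\le|\fB(n)|\le n^2(\log n)^C$ for all large $n$.
\end{theorem}

Let $Y$ be the simple random walk on $\fF$ started at $\rho$, and let $\bP^\fF$ be its conditional law given the forest.

\begin{theorem}[Random walk asymptotics]\label{thm:rw}
Under the hypotheses of Theorem~\ref{thm:vol},
\[
1+d(Y_0,Y_n)=\Theta_\P(n^{1/3})\qquad\text{and}\qquad\bP^\fF(Y_{2n}=\rho)=\Theta_\P(n^{-2/3}).
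\]
Moreover, there is a universal constant $C$ such that, almost surely,
\[
n^{-2/3}(\log n)^{-C}\le\bP^\fF(Y_{2n}=\rho)\le n^{-2/3}(\log n)^C
\]
for all large $n$. In particular, every tree of $\fF$ has spectral dimension $4/3$ almost surely.
\end{theorem}

When the degrees are bounded, the volume has a limit law.

\begin{theorem}[Limit law]\label{thm:law}
Let $(G,\rho)$ be an ergodic unimodular random graph of uniformly bounded degree, and suppose that $\fF$ is almost surely disconnected. Then there is a constant $b\in(0,\infty)$ such that
\[
\lim_{n\to\infty}\E\exp\left(-\theta\frac{|\fB(n)|}{n^2}\right)=\frac1{\cosh^2\sqrt{b\theta/2}}\qquad\text{for every }\theta\ge0.
\]
\end{theorem}

The constant $b$ is given in \eqref{eq:b}. Up to scale, the limit is the volume of a ball about the root in Aldous's self-similar continuum random tree \cite{Ald}.

\begin{corollary}\label{cor}
The conclusions of Theorems~\ref{thm:vol} and~\ref{thm:rw} hold in the following cases.
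\begin{enumerate}
\item[(i)] The edges of $\Z^d$, $d\ge5$, have i.i.d.\ conductances with a finite second moment that are positive with probability greater than $p_c$, and $G$ is the cluster of positive edges at the origin, conditioned to be infinite.
\item[(ii)] $(G,\rho)$ is an ergodic unimodular random graph with $\E[\deg(\rho)^2]<\infty$ that is not hyperfinite.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Theorem 9.4]{BLPS}, the number of trees is almost surely determined by $G$, and it exceeds one if two independent walks can be disjoint with positive probability. In case (i), \cite[Theorem 1.2]{ABDH} shows that almost surely the walk from the origin makes at most $Cc(x)|x|^{2-d}$ visits to $x$ in expectation, for all large $x$. Since $\sum_xc(x)^2|x|^{4-2d}<\infty$ almost surely, two independent walks are eventually disjoint. For case (ii), recall that a unimodular graph with finite expected degree whose wired forest is connected is hyperfinite \cite{AL,AHNR}.
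\end{proof}

Case (i) includes supercritical Bernoulli percolation, to which Theorem~\ref{thm:law} also applies. Case (ii) includes infinite Bernoulli clusters on nonamenable Cayley graphs \cite{BLS}, hyperbolic random triangulations \cite{Cur}, and infinite unimodular Galton--Watson trees with offspring mean in $(1,\infty)$.

\begin{remark}
The infinite trees of a translation-invariant arboreal gas Gibbs measure on $\Z^d$ form the wired forest of the connected subgraph induced by their vertices \cite{HH2}. Our theorems therefore apply to them whenever there is almost surely more than one infinite tree.
\end{remark}

\begin{remark}\label{rem:paths}
The tail estimates that underlie earlier proofs are false in our generality. Attach to each vertex of $\Z^5$ a dangling path, using i.i.d.\ lengths with tail $n^{-1-\eps}$, $0<\eps<1$, and choose the root unimodularly. Our hypotheses hold and all these paths belong to $\fF$. The root then has a descendant at distance $n$ with probability at least of order $n^{-\eps}$, in place of the mean-field value $n^{-1}$. We therefore do not use the resistance criteria of \cite{KM,Lee}, and we make no claim about exit times from balls. We also do not prove a converse to Theorem~\ref{thm:vol}, although $\Z^4$ shows that disconnection cannot simply be dropped.
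\end{remark}

The ergodic theorem describes the branch of a typical vertex, but it gives no rate, so atypical vertices could in principle make up most of a ball. We rule this out by partitioning the forest into finite cells, in each of which the root is uniformly placed. Typical vertices are then counted by a Laplace transform version of the typical times of Hutchcroft and Sousi \cite{HS}, which were applied to intrinsic balls in \cite{HH}. The volume lower bound is a second moment argument based on the capacity of a branch, as in \cite{BJ,HH}. For the displacement we apply a Markov-type inequality to a degenerate metric, following Ganguly and Lee \cite{GL} and Halberstam and Hutchcroft \cite{HH}. In \cite{HH} this metric is supported on vertices with a tall past. We use vertices with many nearby descendants, whose density is controlled by mass transport alone.

\section{Intrinsic volume growth}

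In this section we prove Theorems~\ref{thm:vol} and~\ref{thm:law}, and we assume the hypotheses of Theorem~\ref{thm:vol} throughout. The forest of a recurrent network is connected, so $G$ is transient. Every unimodular law is a mixture of ergodic ones \cite{AL}, almost all of which inherit our hypotheses, and the conclusions of Theorems~\ref{thm:vol} and~\ref{thm:rw} are preserved under mixing. We may therefore assume that $(G,\rho)$ is ergodic.

\medskip\noindent\textbf{Loop-erased random walk.}
Write $\bP_x$ for the law of the random walk $X$ on $G$ from $x$. Let $\tau_S$ and $\tau_S^+$ be the first time and the first positive time at which it visits $S$. For a path $\omega$ that visits each vertex finitely often, set $\ell_0=0$ and $\ell_{i+1}=1+\max\{s:\omega_s=\omega_{\ell_i}\}$, stopping if this maximum is the final time. We call the $\ell_i$ the \textbf{retained times}. The loop erasure is given by $\LE(\omega)_i=\omega_{\ell_i}$, and $|\eta|$ denotes the number of edges of a path $\eta$.

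Wilson's algorithm rooted at infinity \cite{Wil,BLPS} generates $\fF$ together with an orientation in which each vertex has one parent. The \textbf{future} $\Gamma^x=(\Gamma^x_i)_{i\ge0}$ of $x$ is its sequence of ancestors, starting with $x$, and has the law of $\LE(X)$ under $\bP_x$. Given the futures of finitely many vertices, with union $S$, the portion of $\Gamma^x$ up to its first vertex in $S$ has the law of $\LE(X[0,\tau_S])$. If $\tau_S=\infty$ then $\Gamma^x$ avoids $S$. We abbreviate $\Gamma=\Gamma^\rho$.

By reversibility, for $a\in S$, $k\ge0$ and $f\ge0$,
\begin{equation}\label{eq:rev}
\sum_xc(x)\bE_x\bigl[f(X_k,\dots,X_0);\tau_S=k,X_k=a\bigr]=c(a)\bE_a\bigl[f(X_0,\dots,X_k);\tau_S^+>k\bigr].
\end{equation}
Let $\lambda_n=e^{-1/n}$, so that $(1-\lambda_n)^{-1}\le2n$. Summing \eqref{eq:rev} gives, for $A\subseteq S$,
\begin{equation}\label{eq:hit}
\sum_xc(x)\bE_x\bigl[\lambda_n^{\tau_S};\tau_S<\infty,X_{\tau_S}\in A\bigr]\le2n\,c(A).
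\end{equation}

\noindent\textbf{The stationary walk.}
Let $\hat\P$ be the law of $(G,\rho)$ biased by $c(\rho)$, together with a path $(X_k)_{k\in\Z}$ whose two halves are independent walks from $\rho$. This law is invariant under time reversal, and is stationary and ergodic under shifts \cite[Section 4]{AL}. It has the same null sets as $\P$, and our moment assumption says that $\hat\E c(\rho)<\infty$. By Hopf's maximal ergodic theorem \cite{Kre}, almost surely
\[
M(x):=\sup_{N\ge1}\frac1N\sum_{j<N}\bE_xc(X_j)<\infty\qquad\text{for every }x.
\]
Note that $c(x)\le M(x)$ and that $\sum_{j\ge0}\lambda^j\bE_xc(X_j)\le M(x)/(1-\lambda)$ for $0<\lambda<1$.

A time $k$ is a \textbf{cut time} if $X(-\infty,k-1]$ and $X[k,\infty)$ are disjoint. Every non-negative cut time is a retained time of $X[0,\infty)$.

\begin{lemma}\label{lem:cut}
Almost surely there are only finitely many pairs $i\le0\le j$ with $X_i=X_j$, and the cut times have positive density.
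\end{lemma}

\begin{proof}
By transience the first event is shift-invariant, so it has probability zero or one. If it had probability zero, then independent walks from any two vertices would intersect infinitely often almost surely. By \cite{LPS}, each would then hit the loop erasure of the other, and Wilson's algorithm would give a connected forest.

Now let $j\ge0$ be maximal with $X_j\in X(-\infty,0]$, and let $i\le0$ be minimal with $X_i=X_j$. Then $X(-\infty,i-1]$ and $X[j,\infty)$ are disjoint. Summing over the possible values of $i$, $j$ and $X_j$ and using the Markov property, we see that almost surely $G$ has a vertex from which a two-sided walk has a cut time at $0$ with positive probability. The root is such a vertex with positive probability, and the ergodic theorem completes the proof.
\end{proof}

For $K,n\ge1$ define
\[
A_K(n)=\{\Gamma_i:0\le i\le n,\ M(\Gamma_i)\le K\},\qquad Q_K(n)=\sum_{a\in A_K(n)}c(a)\bP_a(\tau^+_\Gamma=\infty).
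\]

\begin{lemma}\label{lem:erg}
Let $\Gamma=\LE(X[0,\infty))$. There is a constant $K$ such that, almost surely,
\[
\sup_{n\ge1}\frac{\ell_n}n<\infty,\qquad\sup_{n\ge1}\frac{c(\Gamma[0,n-1])}n<\infty,\qquad\liminf_{n\to\infty}\frac{Q_K(n)}n>0.
\]
\end{lemma}

\begin{proof}
The first claim holds because $\ell_n$ is at most the $n$th positive cut time. The second then follows from $c(\Gamma[0,n-1])\le\sum_{k<\ell_n}c(X_k)$ and the ergodic theorem.

For the third, let $R=\{X_k:k\in\Z\}$ and $e(v)=\bP_v(\tau_R^+=\infty)$. By Lemma~\ref{lem:cut}, a third independent walk from $\rho$ almost surely has a last visit to $R$, so $e(X_k)>0$ for some $k$. By stationarity, $\hat\P(e(X_0)>0)>0$. Call a time $k$ \emph{exposed} if $e(X_k)\ge1/K$, there are cut times in both $[k-K,k]$ and $[k+1,k+K]$, and
\[
c(X_j)\ge1/K,\qquad M(X_j)\le K,\qquad p_1(X_j,X_{j+1})\ge1/K\qquad\text{for all }j\in[k-K,k].
\]
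If the integer $K$ is large enough then the exposed times have positive density.

Suppose that $k\ge K$ is exposed, and let $j$ be the last time in $[k-K,k]$ with $X_j\in\Gamma$. This time exists because of the first cut time. A walk from $a=X_j$ can follow $X[j,k]$ and then leave $R$ forever, so $c(a)\bP_a(\tau_\Gamma^+=\infty)\ge K^{-K-2}$. Because of the second cut time, $X$ does not visit $a$ after time $k+K$. Hence $a\in A_K(k+K)$, and exposed times that are at least $2K$ apart give distinct vertices $a$. The claim follows.
\end{proof}

\noindent\textbf{Typical times.}
For $v\notin A$ and $0<\lambda\le1$, let $g_A^\lambda(v)=\sum_k\lambda^k\bP_v(X_k=v,k<\tau_A)$. Given a simple path $\eta$ of length $m$ and a set $S$ disjoint from $\eta[0,m-1]$, define
\[
w_S^\lambda(\eta)=\prod_{i=0}^{m-1}\lambda\,\frac{g^\lambda_{S\cup\eta[0,i-1]}(\eta_i)}{g^1_{S\cup\eta[0,i-1]}(\eta_i)}\in(0,1].
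\]
This is the Laplace transform of the time that a walk takes to produce $\eta$.

\begin{lemma}\label{lem:w}
\begin{enumerate}
\item[(a)] The weight $w_S^\lambda(\eta)$ does not decrease when $S$ is enlarged or when $\eta$ is replaced by an initial segment.
\item[(b)] On the event $\tau_S<\infty$, the conditional expectation of $\lambda^{\tau_S}$ given $\LE(X[0,\tau_S])=\eta$ is $w_S^\lambda(\eta)$.
\item[(c)] We have $\bE_x[\lambda^{\ell_m}\mid\LE(X)]=w_\emptyset^\lambda(\LE(X)[0,m])$ for every $m\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decomposing at the first return to $v$ gives
\[
\frac{g_A^1(v)}{g_A^\lambda(v)}=1+g_A^1(v)\,\bE_v\bigl[1-\lambda^{\tau_v^+};\tau_v^+<\tau_A\bigr].
\]
The right side is at least one and decreases with $A$, which proves (a). A path stopped on $S$ has loop erasure $\eta$ exactly when it consists, for each $i<m$ in turn, of a loop at $\eta_i$ avoiding $S\cup\eta[0,i-1]$ followed by a step to $\eta_{i+1}$. Summing over these loops proves (b). For (c), use the same decomposition up to time $\ell_m$. The rest of the path is constrained only to avoid $\eta[0,m-1]$, and its loop erasure is the rest of $\LE(X)$.
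\end{proof}

Call a vertex $x$ \textbf{$K$-good} if $c(x)\ge1/K$ and $w_\emptyset^{\lambda_n}(\Gamma^x[0,n])\ge1/K$ for every $n\ge1$. By Lemmas~\ref{lem:erg} and~\ref{lem:w}(c),
\[
\inf_nw_\emptyset^{\lambda_n}(\Gamma[0,n])\ge\bE_\rho\bigl[\exp(-\sup\nolimits_n\ell_n/n)\mid\Gamma\bigr]>0,
\]
so almost surely the root is $K$-good for some $K$.

\medskip\noindent\textbf{Cells.}
On each tree of $\fF$, independently, choose a function $h$ with values in the $2$-adic integers such that $h(x)=h(\Gamma^x_1)+1$ for all $x$, and such that each $h(x)$ is Haar distributed. This determines the law of $h$ without reference to a root, so the marked network is unimodular.

The letter $N$ will now always denote a power of two. Let $D_N(x)\in\{0,\dots,N-1\}$ be the residue of $h(x)$ modulo $N$. The \textbf{top} of $x$ is its ancestor at distance $D_N(x)$, and the \textbf{cell} $\fC_N(x)$ is the set of descendants of this top within distance $N-1$, including the top itself. The cells form a partition into finite sets, which becomes coarser as $N$ increases. The variable $D_N(\rho)$ is uniform and independent of $(G,\fF)$. Writing $\fC_N=\fC_N(\rho)$, we have
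\begin{equation}\label{eq:cellball}
\fC_N\subseteq\fB(2N-2)\qquad\text{and}\qquad\P(\fB(n)\nsubseteq\fC_N)\le2n/N.
\end{equation}

\begin{lemma}\label{lem:max}
Let $f(x)\ge0$ be a measurable, isomorphism-invariant function of $(G,\fF,x)$. For every $u>0$,
\[
\P\Bigl(\sum_{x\in\fC_N}f(x)>u|\fC_N|\text{ for some }N\Bigr)\le\frac{\E f(\rho)}u.
\]
\end{lemma}

\begin{proof}
Fix $N_0$. Among the cells with $N\le N_0$ on which the average of $f$ exceeds $u$, the maximal ones are disjoint. Let each vertex $x$ of such a maximal cell spread mass $f(x)$ evenly over that cell. The root sends at most $f(\rho)$, and receives more than $u$ if it lies in one of these cells. Apply the mass-transport principle and let $N_0\to\infty$.
\end{proof}

For an integer $K\ge1$, let $\Omega_K$ be the event that the following all hold:
\begin{enumerate}
\item[($\Omega$1)] for every $N$, at least half of the vertices of $\fC_N$ are $K$-good;
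\item[($\Omega$2)] $c(\fC_N)\le K|\fC_N|$ for every $N$;
\item[($\Omega$3)] $c(\Gamma[0,n-1])\le Kn$ for every $n\ge1$;
\item[($\Omega$4)] $Q_K(n)\ge n/K$ for every $n\ge K$.
\end{enumerate}
These events increase with $K$, and $\P(\Omega_K)\to1$ by Lemmas~\ref{lem:erg} and~\ref{lem:max}. The last two conditions depend only on $G$ and $\Gamma$. Our main estimate is the following.

\begin{proposition}\label{prop:cell}
For each $K$ there is $C_K<\infty$ such that, for all $N$ and $0<\eps\le1$,
\begin{align}
\P\bigl(\Omega_K,\ |\fC_N|>\eps^{-1}N^2\bigr)&\le C_K\eps,\label{eq:up}\\
\P\bigl(\Omega_K,\ |\fC_N|<\eps N^2\bigr)&\le C_K\eps^{1/4}.\label{eq:low}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:vol} given Proposition~\ref{prop:cell}]
The proposition gives $|\fC_N|=\Theta_\P(N^2)$, and $|\fB(n)|=\Theta_\P(n^2)$ follows from \eqref{eq:cellball}. By Borel--Cantelli, almost surely
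\begin{equation}\label{eq:as}
k^{-5}4^k\le|\fC_{2^k}|\le k^54^k\qquad\text{for all large }k.
\end{equation}
By \eqref{eq:cellball} and Borel--Cantelli again, for all large $k$ the ball $\fB(2^k)$ contains $\fC_{2^{k-1}}$ and is contained in $\fC_N$, where $N$ is the least power of two exceeding $k^22^k$. This gives the almost sure bounds.
\end{proof}

In the next two subsections, $\P^\Gamma$ and $\E^\Gamma$ denote conditioning on $G$ and $\Gamma$. If the future of $x$ meets $\Gamma$, we write $\eta^x$ for its portion up to the first vertex in $\Gamma$, and $a(x)$ for that vertex. Conditions on $\eta^x$ or $a(x)$ are understood to fail when the future does not meet $\Gamma$.

\subsection{Upper bounds}

\begin{proof}[Proof of \eqref{eq:up}]
If $x\in\fC_N$ then $a(x)\in\Gamma[0,N-1]$ and $\eta^x$ is an initial segment of $\Gamma^x[0,N]$. If $x$ is also $K$-good, then Lemma~\ref{lem:w}(a) gives $K^2c(x)w_\Gamma^{\lambda_N}(\eta^x)\ge1$. Let $J$ be the number of $K$-good vertices in $\fC_N$. Wilson's algorithm, Lemma~\ref{lem:w}(b) and \eqref{eq:hit} give
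\[
\E^\Gamma J\le K^2\sum_xc(x)\bE_x\bigl[\lambda_N^{\tau_\Gamma};\tau_\Gamma<\infty,X_{\tau_\Gamma}\in\Gamma[0,N-1]\bigr]\le2K^2N\,c(\Gamma[0,N-1]).
\]
This is at most $2K^3N^2$ under ($\Omega$3). Since $|\fC_N|\le2J$ under ($\Omega$1), Markov's inequality bounds the probability in \eqref{eq:up} by $4K^3\eps$.
\end{proof}

\subsection{Lower bounds}

Fix integers $n\ge K$ and $t\ge1$, and write $\lambda=\lambda_t$ and $A=A_K(n)$. We will apply Chebyshev's inequality to
\[
Z=\sum_x\zeta(x),\qquad\text{where}\qquad\zeta(x)=c(x)\,w_\Gamma^\lambda(\eta^x)\,\one\bigl(a(x)\in A,\ |\eta^x|\le t\bigr).
\]

\begin{lemma}\label{lem:moments}
We have $\E^\Gamma Z\ge e^{-1}tQ_K(n)$ and $\operatorname{Var}^\Gamma(Z)\le16K^2nt^3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:w}(b),
\begin{equation}\label{eq:zeta}
\E^\Gamma\zeta(x)=c(x)\bE_x\bigl[\lambda^{\tau_\Gamma};\tau_\Gamma<\infty,\ X_{\tau_\Gamma}\in A,\ |\LE(X[0,\tau_\Gamma])|\le t\bigr].
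\end{equation}
Thus $\E^\Gamma Z<\infty$ by \eqref{eq:hit}. Keeping only the walks with $\tau_\Gamma\le t$ and applying \eqref{eq:rev} gives
\[
\E^\Gamma Z\ge\sum_{a\in A}c(a)\sum_{k=0}^t\lambda^k\bP_a(\tau_\Gamma^+>k)\ge e^{-1}tQ_K(n).
\]

For the variance, condition also on a path $\eta^x$ with $\zeta(x)>0$, and set $S=\Gamma\cup\eta^x$ and $I^x=\eta^x\setminus\Gamma$. Continue Wilson's algorithm with a walk from a vertex $y$, stopped on $S$. If it never stops then $\zeta(y)=0$. Otherwise its loop erasure $\eta$ is an initial segment of $\eta^y$, and $w_\Gamma^\lambda(\eta^y)\le w_S^\lambda(\eta)$ by Lemma~\ref{lem:w}(a).

We now apply Lemma~\ref{lem:w}(b) with the set $S$. A walk that stops on $\Gamma$ has $\tau_S=\tau_\Gamma$ and $\eta=\eta^y$, so by \eqref{eq:zeta} such walks contribute at most $\E^\Gamma\zeta(y)$ to the conditional mean of $\zeta(y)$. By \eqref{eq:hit}, the walks that stop on $I^x$ contribute at most $2t\,c(I^x)$ after summation over $y$. Hence
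\[
\E^\Gamma[Z^2]\le(\E^\Gamma Z)^2+2t\sum_x\E^\Gamma[\zeta(x)c(I^x)].
\]
The set $I^x$ is contained in the range of the walk that generates $\eta^x$. Lemma~\ref{lem:w}(b) and \eqref{eq:rev} therefore give
\[
\sum_x\E^\Gamma[\zeta(x)c(I^x)]\le\sum_{a\in A}c(a)\sum_{k\ge1}\lambda^k\sum_{j=1}^k\bE_ac(X_j)\le\sum_{a\in A}\frac{c(a)M(a)}{(1-\lambda)^2}\le4t^2K^2(n+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:low}]
Under ($\Omega$4), Lemma~\ref{lem:moments} gives
\[
\P^\Gamma\Bigl(Z<\frac{nt}{2eK}\Bigr)\le64e^2K^4\,\frac tn.
\]
If $n\le D_N(\rho)\le N-1-t$, then every $x$ with $\zeta(x)>0$ lies in $\fC_N$. In that case $Z\le c(\fC_N)\le K|\fC_N|$ under ($\Omega$2). Hence
\begin{equation}\label{eq:nt}
\P\Bigl(\Omega_K,\ |\fC_N|<\frac{nt}{2eK^2}\Bigr)\le64e^2K^4\,\frac tn+\frac{n+t}N.
\end{equation}
Set $\delta=(8eK^2\eps)^{1/4}$. The claim is trivial if $\delta>1$ or $\eps N^2\le1$. Otherwise $\delta^2N\ge K$, and we may take $n=\lfloor\delta N\rfloor$ and $t=\lfloor\delta^2N\rfloor$. Then $nt/(2eK^2)\ge\delta^3N^2/(8eK^2)\ge\eps N^2$, and the right side of \eqref{eq:nt} is at most $(128e^2K^4+2)\delta$.
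\end{proof}

\subsection{The limit law}

We now prove Theorem~\ref{thm:law}, so we assume that $G$ is a graph with degrees at most $\Delta$. The moments of the volume will be given by a stick-breaking construction, as in \cite{Ald,PR}.

Say that a time $k$ of the stationary walk \textbf{survives} if it is a retained time of $X[\sigma,\infty)$ for a cut time $\sigma\le k$. The choice of $\sigma$ does not matter. Let $\Lambda=\{X_k:k\text{ survives}\}$ and set
\begin{equation}\label{eq:b}
\alpha=\hat\P(0\text{ survives}),\qquad\kappa=\hat\E\bigl[\deg(X_0)\one(0\text{ survives})\bP_{X_0}(\tau_\Lambda^+=\infty)\bigr],\qquad b=\frac\kappa{\alpha^2\,\E\deg(\rho)}.
\end{equation}
Cut times survive, so $\alpha>0$. Between the first and last cut times in $[0,t]$, the retained times of $X[0,t]$ and of $X[0,\infty)$ are exactly the surviving times. By the ergodic theorem, for both of these paths, almost surely
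\begin{equation}\label{eq:lln}
\#\{\text{retained times in }[0,s]\}=\alpha s+o(t)\qquad\text{uniformly in }s\le t.
\end{equation}

Starting from the half-line $[0,\infty)$, repeat the following $k$ times: choose a point of the current tree according to length measure, and attach a segment there whose length is chosen according to Lebesgue measure. Let $v_k$ be the measure of the set of outcomes in which all $k$ tips are within distance one of $0$.

Equivalently, an outcome is a collection of binary trees with labelled leaves planted on the half-line, with Lebesgue measure on the positions and edge lengths. The exponential generating function $U(r)$ for one planted tree of height at most $r$ satisfies $U(r)=\int_0^r(\theta+U(s)^2/2)\,ds$. Thus $U(r)=\sqrt{2\theta}\tan(r\sqrt{\theta/2})$, and for small $\theta\ge0$,
\begin{equation}\label{eq:gf}
\sum_{k\ge0}v_k\frac{\theta^k}{k!}=\exp\int_0^1U(r)\,dr=\frac1{\cos^2\sqrt{\theta/2}}.
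\end{equation}

Given $\mathbf x=(x_1,\dots,x_k)\in\fB(n)^k$, let $\cT_0=\Gamma$. For $j\ge1$, let $\pi^j$ be the future of $x_j$ up to its first vertex in $\cT_{j-1}$, and let $\cT_j=\cT_{j-1}\cup\pi^j$. Set
\[
L=\sum_j|\pi^j|\le kn,\qquad W(\mathbf x)=\prod_jw^{\lambda_n}_{\cT_{j-1}}(\pi^j),\qquad R(\mathbf x)=e^{L/(\alpha n)}W(\mathbf x).
\]

\begin{proposition}\label{prop:mom}
For each $k\ge1$, as $n\to\infty$,
\[
n^{-2k}\,\E\sum_{\mathbf x\in\fB(n)^k}R(\mathbf x)\to b^kv_k\qquad\text{and}\qquad n^{-2k}\,\E\sum_{\mathbf x\in\fB(n)^k}(R(\mathbf x)-1)_+\to0.
\]
\end{proposition}

\begin{proof}
\textbf{Reversing the walks.} Generate $\Gamma=\LE(X^0)$ and then $\pi^1,\dots,\pi^k$ by Wilson's algorithm. Applying Lemma~\ref{lem:w}(b) and \eqref{eq:rev} at each stage shows that $\E\sum_{\mathbf x}R(\mathbf x)$ is the expectation of
\begin{equation}\label{eq:sum}
\sum e^{(L/\alpha-T)/n}\,\one(\mathbf x\in\fB(n)^k)\prod_{j=1}^k\frac{\psi_j}{\deg(x_j)},\qquad T=t_1+\dots+t_k.
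\end{equation}
The sum is over \emph{indices} $(i_j,s_j,t_j)_{j\le k}$ with $0\le i_j<j$ and $t_j\ge0$, where $s_j\ge0$ if $i_j=0$ and $1\le s_j\le t_{i_j}$ otherwise. Its terms are defined as follows.
\begin{itemize}
\item $X^j$ is a fresh walk from $a_j=X^{i_j}_{s_j}$, and $x_j=X^j_{t_j}$. We call $X^{i_j}$ the \emph{parent} of $X^j$.
\item $\pi^j$ is the loop erasure of the reversal of $X^j[0,t_j]$.
\item $\psi_j$ equals $\deg(a_j)$ if the time $s_j$ is retained in the loop erasure of the parent (reversed if $i_j\ge1$) and $X^j[1,t_j]$ avoids $\cT_{j-1}$. Otherwise $\psi_j=0$.
\end{itemize}
For fixed indices, these walks form a random walk indexed by a tree with $k$ junctions. Under $\hat\P$, its restriction to any geodesic of this tree is a piece of the stationary walk. The density of $\P$ with respect to $\hat\P$ is at most $\Delta$, so errors that are small under $\hat\P$ are small under $\P$.

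\smallskip\noindent\textbf{Discarding indices.} In a nonzero term, each $a_j$ lies in $\cT_{j-1}\cap\fB(n)$, which has at most $k(n+1)$ vertices. The conditional expectation of \eqref{eq:sum} given $G$ and $X^0$ is therefore $O(n^{2k})$. Since $\P(\ell_n(X^0)>2n/\alpha)\to0$, we may assume that $s_j\le2n/\alpha$ whenever $i_j=0$.

Each term is at most $\Delta^ke^{k/\alpha}e^{-T/n}$. At a cost of at most $\eps n^{2k}$, we may therefore also assume that $T\le n/\delta$, and that the root, junctions and leaves of the index tree are at mutual distance at least $\delta n$. Here $\delta=\delta(\eps)>0$. The estimates below are uniform over such indices.

\smallskip\noindent\textbf{Lengths.} By \eqref{eq:lln}, with probability tending to one the following holds if all the $\psi_j$ are nonzero: the distances in $\cT_k$ between $\rho$, the $a_j$ and the $x_j$ are $\alpha$ times the corresponding index distances, up to an error $o(n)$. We may therefore replace the exponential in \eqref{eq:sum} by one. We may also replace the indicator by the condition that every leaf is within index distance $n/\alpha$ of the root. The number of indices satisfying this last condition is $(v_k+o(1))(n/\alpha)^{2k}$.

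\smallskip\noindent\textbf{Junctions.} Define $\psi_j^{(m)}$ in the same way as $\psi_j$, but using only the first $m$ steps of $X^j$, and only the loop erasure of the portion of the parent within $m$ steps of $s_j$. By Lemma~\ref{lem:cut}, applied to the finitely many geodesics through the junction, the following hold with probability tending to one as $m\to\infty$, uniformly in large $n$:
\begin{itemize}
\item any two points of the index tree on different arms of the junction that are mapped to the same vertex are within distance $m/4$ of the junction;
\item on each side of the junction, the parent has a cut time at distance between $m/4$ and $m/2$.
\end{itemize}
On this event $\psi_j=\psi_j^{(m)}$. The same argument, with three infinite arms, shows that $\kappa_m:=\hat\E\psi_j^{(m)}\to\kappa$ as $m\to\infty$.

\smallskip\noindent\textbf{Averaging.} Fix $m$ and $(i_j)$, and average $\E\prod_j\psi_j^{(m)}/\deg(x_j)$ over a box of values of $(s_j,t_j)_{j\le k}$ whose side is a small multiple of $n$. Average first over $t_k$. By the $L^1$ ergodic theorem, this replaces $1/\deg(x_k)$ by $\hat\E[1/\deg(\rho)]=1/\E\deg(\rho)$, with error $o(1)$. Integrating out $X^k$ now turns $\psi_k^{(m)}$ into a bounded stationary function along the parent, and averaging over $s_k$ replaces it by $\kappa_m$. Both steps are valid because the other factors are bounded and do not involve $X^k$, $s_k$ or $t_k$.

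Repeating this for $k-1,\dots,1$ shows that the average tends to $(\kappa_m/\E\deg(\rho))^k$. Summing over boxes, and then letting $m\to\infty$ and $\eps\to0$, proves the first claim.

For the second, note that $R(\mathbf x)$ is the conditional mean of $e^{(L/\alpha-T)/n}$ given the branches. By Jensen's inequality, $\E\sum_{\mathbf x}(R(\mathbf x)-1)_+$ is at most the expectation of \eqref{eq:sum} with the extra factor $(1-e^{(T-L/\alpha)/n})_+$. This factor lies in $[0,1]$, and it tends to zero by the estimate on lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
By Theorem~\ref{thm:vol}, we may pass to a subsequence along which $|\fB(n)|/n^2$ converges in law to a positive random variable $\xi$. We claim that $\E\xi^k=b^kv_k$ for every $k$. The theorem then follows from \eqref{eq:gf} and analytic continuation, with $b>0$ because $\xi>0$.

Fix $\eps>0$, and call $x$ \emph{regular} if $w_\emptyset^{\lambda_n}(\Gamma^x[0,j])\ge(1-\eps)e^{-j/(\alpha n)}$ for all $j\le n$. By \eqref{eq:lln} and Lemma~\ref{lem:w}(c), the root is regular with probability tending to one. It follows from Lemma~\ref{lem:max}, Proposition~\ref{prop:cell} and \eqref{eq:cellball} that the number of irregular vertices in $\fB(n)$ is $o(n^2)$ in probability. If $x_1,\dots,x_k$ are all regular then $R(\mathbf x)\ge(1-\eps)^k$ by Lemma~\ref{lem:w}(a). Fatou's lemma and Proposition~\ref{prop:mom} give $(1-\eps)^k\E\xi^k\le b^kv_k$, and we let $\eps\to0$.

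For the reverse inequality, let $S_n=n^{-2k}\sum_{\mathbf x}\min(R(\mathbf x),1)$. Then $S_n\le(|\fB(n)|/n^2)^k$, and $\E S_n\to b^kv_k$ by Proposition~\ref{prop:mom}. Lemma~\ref{lem:w}(a) shows that $W(\mathbf x)W(\mathbf x')\le W(\mathbf x,\mathbf x')$ for any two tuples, so
\[
S_n^2\le e^{2k/\alpha}n^{-4k}\sum_{\mathbf y\in\fB(n)^{2k}}R(\mathbf y).
\]
The right side has bounded expectation. Hence $(S_n)$ is uniformly integrable, and $b^kv_k\le\E\xi^k$.
\end{proof}

\section{Random walk}

We now deduce Theorem~\ref{thm:rw} from the volume estimates. Write $\deg_\fF$ for degrees in the forest. Every vertex has one parent, so $\E\deg_\fF(\rho)=2$ by mass transport. Let $\P^*$ be $\P$ biased by $\deg_\fF(\rho)/2$. Under $\P^*$, the marked network seen from $Y$ is stationary and reversible \cite[Section 4]{AL}. The two laws are mutually absolutely continuous, so they have the same tight families of random variables.

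\subsection{Upper bounds on displacement via a degenerate metric}

The next estimate replaces the usual resistance hypothesis. It uses nothing about $\fF$ beyond unimodularity and the orientation.

\begin{proposition}\label{prop:disp}
For all $N$, all integers $L\ge2$ and $t\ge1$, and all $V>0$,
\[
\P^*\bigl(d(Y_0,Y_t)>2LN,\ |\fC_N(Y_0)|\ge V,\ |\fC_N(Y_t)|\ge V\bigr)\le\frac{1200\,t}{LNV}.
\]
\end{proposition}

\begin{proof}
Call a vertex \emph{heavy} if it has at least $V$ descendants within distance $2LN$. By mass transport, the root has on average one descendant at each distance. Thus
\[
\sigma^2:=\P(\rho\text{ is heavy})\le3LN/V.
\]
Define $H$, up to an additive constant on each tree, by $H(\Gamma^x_1)-H(x)=\one(x\text{ is heavy})$. The increments $\delta_s=H(Y_{s+1})-H(Y_s)$ satisfy $\E^*\delta_s^2=\sigma^2$, again by mass transport.

We use the forward--backward martingale decomposition \cite{LZ,NPSS}. Let $\beta(x)$ be the mean increment of $H$ in one step from $x$, and set $A_s=\delta_s-\beta(Y_s)$ and $B_s=-\delta_s-\beta(Y_{s+1})$. The $A_s$ are martingale differences, and by reversibility the $B_s$ are martingale differences in reversed time. Each of $A_s$, $B_s$ and $\beta(Y_s)$ has $L^2$ norm at most $\sigma$, and
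\[
2(H(Y_s)-H(Y_0))=\sum_{r<s}A_r-\sum_{r<s}B_r+\beta(Y_0)-\beta(Y_s).
\]
By Doob's inequality, the maxima over $s\le t$ of the absolute values of the two sums have $L^2$ norms at most $2\sigma\sqrt t$ and $4\sigma\sqrt t$. The maximum of $|\beta(Y_0)-\beta(Y_s)|$ has $L^2$ norm at most $\sigma+\sigma\sqrt{t+1}\le3\sigma\sqrt t$. Therefore
\begin{equation}\label{eq:LZ}
\E^*\max_{s\le t}\bigl(H(Y_s)-H(Y_0)\bigr)^2\le25t\sigma^2.
\end{equation}

Suppose that the event in the proposition holds, and let $z$ be the first common ancestor of $Y_0$ and $Y_t$. The walk visits $z$ by time $t$, and $d(x,z)>LN$ for some $x\in\{Y_0,Y_t\}$. For $N\le i<LN$, all the vertices of $\fC_N(x)$ are descendants of $\Gamma^x_i$ within distance $2LN$, so $\Gamma^x_i$ is heavy. Hence $H(z)-H(x)\ge(L-1)N\ge LN/2$, and so $\max_{s\le t}|H(Y_s)-H(Y_0)|\ge LN/4$. The claim follows from \eqref{eq:LZ} and Markov's inequality.
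\end{proof}

\subsection{Proof of Theorem~\ref{thm:rw}}

Let $q_n(x)=\bP^\fF(Y_n=x)/\deg_\fF(x)$. It suffices to prove the return probability estimates for $q_{2n}(\rho)$, which is decreasing in $n$. We use two standard inequalities \cite{BCK,KM}, valid for all $n,r\ge1$:
\begin{equation}\label{eq:hk}
q_{2n}(\rho)\le\frac4{|\fB(r)|}+\frac rn,\qquad\qquad\bP^\fF(Y_n\in\fB(r))^2\le2q_{2n}(\rho)|\fB(r+1)|.
\end{equation}
To see the first, let $f=q_{2n}+q_{2n+1}$. By the spectral theorem its Dirichlet energy is at most $f(\rho)/n$. Some $x\in\fB(r)$ has $f(x)\le2/|\fB(r)|$, and Cauchy--Schwarz along the path from $\rho$ to $x$ gives $f(\rho)\le2/|\fB(r)|+(rf(\rho)/n)^{1/2}$. The second inequality follows from Cauchy--Schwarz, since the degrees in $\fB(r)$ sum to at most $2|\fB(r+1)|$.

\medskip\noindent\textbf{Return probability upper bound.}
Take $r=\lceil n^{1/3}\rceil$ in the first inequality of \eqref{eq:hk}. Theorem~\ref{thm:vol} gives $q_{2n}(\rho)=O_\P(n^{-2/3})$, and also the almost sure upper bound.

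\medskip\noindent\textbf{Displacement upper bound.}
Choose $N\in[n^{1/3},2n^{1/3}]$ and $V=\eps N^2$. By Proposition~\ref{prop:disp} and stationarity,
\[
\P^*\bigl(d(Y_0,Y_n)>2LN\bigr)\le2\P^*\bigl(|\fC_N|<\eps N^2\bigr)+\frac{1200}{\eps L}.
\]
By Proposition~\ref{prop:cell}, the first term tends to zero with $\eps$, uniformly in $N$. Taking $L$ large gives $1+d(Y_0,Y_n)=O_\P(n^{1/3})$.

\medskip\noindent\textbf{Displacement lower bound.}
Let $r=\lfloor\delta n^{1/3}\rfloor$. If $r=0$ then $1+d(Y_0,Y_n)>\delta n^{1/3}$ trivially. Otherwise the second inequality of \eqref{eq:hk} bounds $\bP^\fF(Y_n\in\fB(r))^2$ by $\delta^2$ times a family of random variables that is tight in both $n$ and $\delta$. Hence $\sup_n\P(1+d(Y_0,Y_n)\le\delta n^{1/3})\to0$ as $\delta\to0$.

\medskip\noindent\textbf{Return probability lower bound.}
Let $r=\lceil Ln^{1/3}\rceil$. By the displacement upper bound and Markov's inequality, $\bP^\fF(Y_n\in\fB(r))\ge1/2$ with probability tending to one as $L\to\infty$, uniformly in $n$. On this event $q_{2n}(\rho)\ge1/(8|\fB(r+1)|)$ by \eqref{eq:hk}. Theorem~\ref{thm:vol} now gives $q_{2n}(\rho)=\Theta_\P(n^{-2/3})$.

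\medskip\noindent\textbf{Almost sure lower bound.}
In this step we condition on $h$ as well as on $\fF$, which does not change the law of $Y$. Call $x$ \emph{$K$-thick} if $|\fC_{2^k}(x)|\ge4^k/(Kk^5)$ for all $k\ge1$. By \eqref{eq:as}, the probability that $\rho$ is $K$-thick tends to one as $K\to\infty$. By Hopf's maximal inequality, there is almost surely an integer $K$ such that $\rho$ is $K$-thick and
\[
\sup_{T\ge1}\frac1T\sum_{t<T}\bP^\fF(Y_t\text{ is not $K$-thick})\le\frac18.
\]
In particular, the average of these probabilities over $T\le t<2T$ is at most $1/4$.

Now take $N=2^k$, $T=N^3$, $L=k^7$ and $V=N^2/(Kk^5)$. For each fixed $K$, Proposition~\ref{prop:disp} shows that
\[
\frac1T\sum_{T\le t<2T}\bP^\fF\bigl(d(Y_0,Y_t)>2k^7N,\text{ and $Y_0$ and $Y_t$ are $K$-thick}\bigr)
\]
has $\P^*$-mean at most $2400K/k^2$. This is summable in $k$, so these averages tend to zero almost surely. Thus, for all large $k$, some $t\in[T,2T)$ satisfies $\bP^\fF(Y_t\in\fB(2k^7N))\ge1/2$. By \eqref{eq:hk} and Theorem~\ref{thm:vol},
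\[
q_{2T}(\rho)\ge q_{2t}(\rho)\ge\frac1{8|\fB(2k^7N+1)|}\ge T^{-2/3}(\log T)^{-C}
\]
for a universal constant $C$ and all large $k$. Monotonicity extends this bound from the times $T=8^k$ to all large times, after increasing $C$. \qed

\end{document}
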